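\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\newcommand{\R}{\mathbb R}
\newcommand{\from}{\colon}

\begin{document}

\title[Geodesic triangulations of spheres]{Spaces of Geodesic Triangulations of $S^2$ Are Cells Modulo Rotations, but Those of $S^3$ Need Not Be}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the geodesic triangulations of the round $2$-sphere with a given combinatorial type and $n$ vertices form a space homeomorphic to $\SO(3)\times\R^{2n-3}$. This is the last case of a conjecture of Connelly, Henderson, Ho and Starbird. We also prove that on every closed manifold of constant curvature and dimension at least three, every finite complex is a homotopy retract of a space of geodesic triangulations.
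\end{abstract}
\maketitle

\section{Introduction}

A geodesic triangulation is determined, at least locally, by the positions of its vertices. The triangulations of a given combinatorial type therefore form a finite-dimensional manifold, and one may ask how much of the diffeomorphism group this manifold remembers.

For a closed orientable surface, the identity component of that group is well understood. It has the homotopy type of $\SO(3)$ in genus zero, by Smale~\cite{Smale}, and of a torus or a point in higher genus, by Earle--Eells~\cite{EE}. Connelly--Henderson--Ho--Starbird~\cite{CHHS} conjectured that, for a metric of constant curvature, every space of geodesic triangulations has the same homotopy type.

The subject began with the sphere. Cairns announced in 1941 that its spaces of geodesic triangulations are products of $\SO(3)$ with Euclidean spaces (see \cite{Cerf}), but his paper~\cite{Cairns} proves only that they are connected. After work of Ho~\cite{Ho}, Bloch--Connelly--Henderson~\cite{BCH} showed that the corresponding spaces for convex polygons are cells. Versions of Tutte's embedding theorem later settled the conjecture for flat tori~\cite{EL,LWZtori} and for negatively curved surfaces~\cite{LWZ}, where Luo--Rao--Wu--Zhu~\cite{LRWZ} showed that the spaces are again cells.

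On the sphere, partial results cover the Delaunay triangulations~\cite{LWZsphere} and certain families that Awartani--Henderson~\cite{AH} move into a hemisphere by sliding vertices along meridians. Erickson--Howard~\cite{EH} developed this sliding into an approach to graph morphing. A recent preprint of Cerf~\cite{Cerf} announces Cairns' statement in full. Its last section asserts that restricting a geodesically triangulated disk to its triangular boundary is a locally trivial fibration, even where the boundary passes through a great circle, and cites the Palais--Cerf theorem. That theorem concerns smooth embeddings, and its trivializations do not keep edges geodesic. For general polygonal boundaries the analogous assertion is false~\cite[Lemma 4.2]{Luo}. We therefore regard this step as unproved. The argument given here is independent of \cite{Cerf}.

In higher dimensions, the geodesic triangulations of $S^d$ modulo $\GL_{d+1}(\R)$ are, up to homotopy, the configuration spaces (or spaces of flattenings) in the Gabrielov--Gelfand--Losik formula for the first Pontryagin class~\cite{GGL}. Gaifullin~\cite[Section 3]{Gaifullin} records that even their connectedness is unknown for $d=3$. The theorems of Hatcher~\cite{Hatcher} and Gabai~\cite{Gabai} on diffeomorphisms might suggest that $S^3$ and hyperbolic $3$-manifolds behave like surfaces. On the other hand, Starbird~\cite{Starbird} found linear embeddings of a complex in $\R^3$ that are isotopic but not linearly isotopic.

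We decide the conjecture on $S^2$ and its analogue in all higher dimensions.

\begin{theorem}\label{main}
Every space of geodesic triangulations of the round $2$-sphere is homeomorphic to the product of $\SO(3)$ and a Euclidean space.
\end{theorem}

\begin{theorem}\label{high}
Let $M$ be a closed manifold of constant curvature and dimension at least three. Every nonempty finite complex is a homotopy retract of a space of geodesic triangulations of $M$.
\end{theorem}

\subsection{Setup of Theorems \ref{main} and \ref{high}}
We use the unit sphere, the hyperplane $x_{d+1}=1$ and the hyperboloid in $\R^{d+1}$ as models of constant curvature. A \emph{geodesic simplex} is the radial projection to the model of an affine simplex whose vertices are linearly independent points of the model. Let $T$ be a simplicial complex. A \emph{geodesic triangulation} is a homeomorphism $|T|\to M$ whose restriction to each simplex lifts to such a projection. On $S^2$ the faces are thus convex triangles with sides shorter than $\pi$. Let $X(M,T,\psi)$ be the space of geodesic triangulations homotopic to $\psi$, with the uniform topology.

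For an oriented simplicial $2$-sphere $T$, write $X(T)$ for the space of orientation-preserving geodesic triangulations of $S^2$. It is nonempty by Steinitz's theorem. Its elements satisfy
\begin{equation}\label{positive}
\det(\varphi(p),\varphi(q),\varphi(r))>0\quad\text{for every oriented face }pqr.
\end{equation}
Any placement of the vertices satisfying \eqref{positive} defines a branched covering of $S^2$, which is a homeomorphism when its degree is one. Hence a path of such placements that starts in $X(T)$ stays in $X(T)$. The precise forms of our results are as follows.

\begin{theorem}\label{main2}
If $T$ has $n$ vertices, then $X(T)$ is homeomorphic to $\SO(3)\times\R^{2n-3}$.
\end{theorem}

\begin{theorem}\label{high2}
Let $M$ be a closed $d$-manifold of constant curvature with $d\geq3$, and let $Z$ be a nonempty finite simplicial complex. Every geodesic triangulation of $M$ has a subdivision $(T,\psi)$, altering only the interior of one $d$-simplex, for which there are continuous maps
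\[
Z\xrightarrow{\ \sigma\ }X(M,T,\psi)\xrightarrow{\ \rho\ }Z
\]
with $\rho\circ\sigma$ homotopic to the identity. If $M=S^d$, then $\rho$ is invariant under linear transformations of $\R^{d+1}$.
\end{theorem}

In particular, the space of flattenings of a simplicial $3$-sphere can be disconnected, and any finitely presented group can be a retract of the fundamental group of one of its components.

\subsection{Organization}
Section~\ref{sec:prep} lists the known results that we use. Section~\ref{sec:main} deduces Theorem~\ref{main2} from a key lemma, which says that the longitudes of the vertices can be changed until the triangulation slides into a hemisphere. Section~\ref{sec:homotopy} constructs this homotopy by untwisting the triangulation from the north pole downward. Three auxiliary propositions are proved in Section~\ref{sec:aux}. Section~\ref{sec:high}, which can be read directly after Section~\ref{sec:prep}, proves Theorem~\ref{high2}.

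\section{Preparations for the Main Theorems}\label{sec:prep}

\subsection{Tutte's theorem and mean value coordinates}

\begin{theorem}[\cite{Tutte,Floater}]\label{tutte}
Let $D$ be a simplicial disk. Place its boundary vertices, in cyclic order, at the vertices of a strictly convex polygon. Choose a weight $w_{pq}>0$ for every interior vertex $p$ and neighbor $q$. Then the equations $\sum_qw_{pq}(v_q-v_p)=0$ determine the positions $v_p$ of the interior vertices, continuously in the data, and these positions define a linear embedding of $D$.
\end{theorem}

Conversely, mean value coordinates~\cite{MVC} assign to each such embedding, continuously, weights that reproduce it. The two facts were combined in \cite{Luo} to contract spaces of planar triangulations.

\subsection{Linear inequalities}
Let $a_1,\dots,a_m$ be vectors in a real vector space. Gordan's theorem says that if no linear functional is positive on all of them, then $\sum\lambda_ia_i=0$ for some nonzero $\lambda\geq0$. Stiemke's theorem says that if they satisfy no relation with all $\lambda_i>0$, then some functional is nonnegative on all of them and positive on one.

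We also use that an open subset of $K\times\R^m$ with nonempty convex fibers over a metric space $K$ has a continuous section, obtained by a partition of unity.

\subsection{Two results from piecewise linear topology}

\begin{theorem}[\cite{Stallings}]\label{stallings}
If $F$ is a contractible smooth manifold without boundary, $k\geq1$ and $k+\dim F\geq5$, then $\R^k\times F$ is homeomorphic to a Euclidean space.
\end{theorem}

\begin{theorem}[{\cite[Theorem I.2.A]{Bing}}]\label{bing}
Every finite linear simplicial complex in $\R^3$ is a subcomplex of a linear triangulation of a convex polyhedron.
\end{theorem}

\section{Proof of the Main Theorem}\label{sec:main}

\subsection{Projections and lifts}
Fix a vertex $o$ of $T$. Let $Y\subset X(T)$ consist of the triangulations that send $o$ to the north pole $(0,0,1)$. Let $D$ be the disk obtained by deleting the open star of $o$, and let $V$ be its vertex set. For $\varphi\in Y$ write $\varphi(p)=(u_p,z_p)\in\mathbb C\times\R$, and call $u\in\mathbb C^V$ the \emph{projection} of $\varphi$.

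For any $u\in\mathbb C^V$ put $[pq]=\det(u_p,u_q)$. For a face $opq$, condition \eqref{positive} reads $[pq]>0$. For an oriented face $t=pqr$ of $D$ it reads
\begin{equation}\label{lift}
d_t(u,z):=z_p[qr]+z_q[rp]+z_r[pq]>0.
\end{equation}
A \emph{lift} of $u$ is a vector $z\in\R^V$ satisfying \eqref{lift} for all faces of $D$. It is \emph{southern} if $z_p<0$ for all $p$ and $z_p=-|u_p|$ on $\partial D$. The lifts of $u$ form a convex set, and so do the southern lifts. This convexity also underlies \cite{AH,EH}. For $\omega\in\R^V$, define $u^\omega_p=e^{i\omega_p}u_p$.

\begin{lemma}\label{key}
For every compact $K\subset Y$ there is a continuous map $\omega\from K\times[0,1]\to\R^V$ such that, for each $\varphi\in K$ with projection $u$,
\begin{enumerate}
\item $\omega(\varphi,0)=0$, and each $\omega(\varphi,s)$ is constant on $\partial D$;
\item $u^{\omega(\varphi,s)}$ has a lift for every $s$;
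\item $u^{\omega(\varphi,1)}$ has a southern lift.
\end{enumerate}
\end{lemma}

We prove this lemma in Section~\ref{sec:homotopy}.

\subsection{Contraction of compact families}

\begin{proof}[Proof of Theorem \ref{main2}]
Fix an oriented face $oab$, and let $Y_1\subset Y$ be defined by $u_a\in\R_{>0}$. Then $X(T)\cong\SO(3)\times Y_1$, and rotation about the vertical axis retracts $Y$ onto $Y_1$.

Let $Y_0\subset Y_1$ consist of the triangulations for which $z$ is southern. The central projection $p\mapsto-u_p/z_p$ identifies $Y_0$ with the space of linear embeddings of $D$ whose boundary is inscribed in the unit circle, with a fixed orientation, with $a$ at $1$, and with all arcs shorter than $\pi$. The possible arc lengths form a convex set. By Theorem~\ref{tutte} and mean value coordinates, $Y_0$ is a retract of the product of this set with the convex set of weights. So $Y_0$ is contractible.

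Let $K\subset Y_1$ be compact, and apply Lemma~\ref{key}. Choose lifts of $u^{\omega(\varphi,s)}$ continuously over $K\times[0,1]$, and southern lifts continuously over $K\times\{1\}$. Join the original heights linearly to the chosen lifts at $s=0$, let $s$ run to $1$, and then move linearly to the southern lifts. Condition \eqref{positive} holds throughout. After normalizing vectors and retracting to $Y_1$, this deforms $K$ into $Y_0$. Hence all homotopy groups of the manifold $Y_1$ vanish, and $Y_1$ is contractible.

For $\varphi\in Y_1$, the vectors $\varphi(a)$ and $\varphi(b)$ are positive multiples of $e_1+\alpha e_3$ and $e_2+\beta e_1+\gamma e_3$ for a unique $(\alpha,\beta,\gamma)\in\R^3$. Apply the linear map that fixes $e_3$ and sends these two vectors to $e_1$ and $e_2$. This gives $Y_1\cong\R^3\times F$, where $F$ is the space of triangulations sending $o,a,b$ to $e_3,e_1,e_2$. Thus $F$ is a contractible manifold of dimension $2n-6\geq2$, and Theorem~\ref{stallings} applies.
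\end{proof}

\section{Construction of the Homotopy in Lemma \ref{key}}\label{sec:homotopy}

A triangulation can be prevented from sliding south by a belt of long edges that all lean the same way, as in a twisted antiprism. We repeatedly rotate the part above the highest belt so as to shorten these edges. The main task is to show that lifts continue to exist.

\subsection{Spans and cores}
Fix $\varphi\in Y$. Call a simplex of $D$ \emph{polar} if its closed image contains the south pole. No simplex of $\partial D$ is polar, since a face at $o$ cannot contain antipodal points. The polar faces form the star of one vertex, edge or face. We call the boundary cycle of their union the \emph{rim}.

The \emph{span} $\theta_{pq}\in(-\pi,\pi)$ of a nonpolar edge is the change in longitude from $p$ to $q$. The directed edge is \emph{eastward}, \emph{vertical} or \emph{westward} according as its span is positive, zero or negative. We use the following elementary facts.
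\begin{itemize}
\item The spans around a nonpolar face sum to zero, and at most one of them vanishes. If none does, the vertices can be named $l,m,r$ with $\theta_{lm},\theta_{mr}>0$. We call $m$ the \emph{middle} of the face.
\item Both $\partial D$ and the rim are eastward cycles. Every simple eastward cycle separates the poles.
\item Every nonpolar vertex has an eastward and a westward edge, since all face angles are less than $\pi$.
\end{itemize}

A vector $\omega\in\R^V$ is a \emph{shortening} of $\varphi$ if it is constant on $\partial D$, vanishes at the vertices of all polar faces, and
\[
\theta^\omega_{pq}:=\theta_{pq}+\omega_q-\omega_p
\]
lies in the closed interval between $0$ and $\theta_{pq}$ for every nonpolar edge. It is \emph{strict} if $\theta^\omega_{pq}\neq0$ whenever $\theta_{pq}\neq0$. A path of nonpolar edges is \emph{allowed} if $\theta^\omega\geq0$ on each of its directed edges. Eastward paths are allowed. The \emph{core} of $\omega$ is the set of vertices that are joined to $\partial D$ by allowed paths in both directions. It is connected and contains $\partial D$. An edge $pq$ \emph{leaves} a set $C$ if $p\in C$ and $q\notin C$.

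\begin{lemma}\label{core}
The core $C$ of a shortening $\omega$ satisfies one of the following.
\begin{enumerate}
\item $C$ contains every nonpolar vertex. We then call $\omega$ \emph{complete}.
\item $C$ is disjoint from the polar faces, and the values of $\theta^\omega$ on the edges leaving $C$ are nonzero and have the same sign.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $pq$ be a nonpolar edge leaving $C$. Then $\theta^\omega_{pq}\neq0$. If $\theta^\omega_{pq}>0$, then $q$ can be reached from $\partial D$ by an allowed path but cannot reach $\partial D$. Following eastward edges from $q$, we find a simple eastward cycle $\gamma^+$ all of whose vertices have these two properties. If $\theta^\omega_{pq}<0$, we similarly find an eastward cycle $\gamma^-$ whose vertices can reach $\partial D$ but cannot be reached from it.

If both cycles exist, they are disjoint and one lies north of the other. An allowed path between $\partial D$ and the southern cycle meets the northern one, which is a contradiction. So only one sign occurs, and (2) holds if $C$ misses the rim. If $C$ meets the rim, then no eastward cycle is disjoint from $C$. In that case no nonpolar edge leaves $C$, and (1) holds.
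\end{proof}

\subsection{Untwisting}

\begin{lemma}\label{untwist}
There is a continuous map $\omega^*\from Y\times[0,1]\to\R^V$ such that $\omega^*(\varphi,0)=0$, each $\omega^*(\varphi,s)$ is a shortening of $\varphi$ vanishing outside its core, and $\omega^*(\varphi,1)$ is complete.
\end{lemma}

\begin{proof}
We concatenate stages $j=1,\dots,|V|$. Before stage $j$, we assume that the current shortening depends continuously on $\varphi$ and is either complete or has a core with at least $j$ vertices.

If it is not complete and its core $C$ has exactly $j$ vertices, let $\tau$ be the value of $\theta^\omega$ of least modulus on the edges leaving $C$. During the stage we add to $\omega$ a multiple of the indicator function of $C$, running linearly from $0$ to $\tau$. In all other cases we put $\tau=0$ and do nothing. By Lemma~\ref{core} we obtain shortenings. The spans inside $C$ do not change, so the core does not shrink. At the end an edge leaving $C$ has span zero, so the core has grown.

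To check continuity, let $\varphi_k\to\varphi$. Suppose first that the stage moves $\varphi$. The edges leaving $C$ keep their common sign for large $k$, so the core $C_k$ for $\varphi_k$ is contained in $C$. Hence $C_k=C$ and $\tau_k\to\tau$.

Suppose next that the stage moves every $\varphi_k$ but not $\varphi$. We may assume that $C_k=C'$ and the sign of $\tau_k$ are constant. For large $k$, the rim of $\varphi$ is an eastward cycle of $\varphi_k$ that meets the rim of $\varphi_k$. So $C'$ misses it, and all edges meeting $C'$ are nonpolar for $\varphi$. Their spans therefore converge, and $C'$ is contained in the core for $\varphi$. The inclusion is proper, because $\varphi$ is not moved. This forces an edge leaving $C'$ to have limit span zero. Thus $\tau_k\to0$.
\end{proof}

\subsection{Steps and stresses}
For the rest of this section and in Section~\ref{sec:aux}, we multiply each nonpolar $\varphi(p)$ by the factor, at least $1$, that makes $|u_p|=1$. This does not affect the existence of lifts or southern lifts. Let $\omega$ be a strict shortening of $\varphi$, and put $v=u^\omega$. In this subsection $[pq]$ means $\det(v_p,v_q)$.

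Let $p$ be a nonpolar interior vertex of $D$, and leave $\varphi(p)$ due north. If we run along a vertical edge $pq$, we call $p\to q$ a \emph{step} and put $A_{pq}=1$. Otherwise we enter a nonpolar face with middle $p$ and other vertices $l,r$. We then call $p\to l$ and $p\to r$ \emph{steps}, and put
\begin{equation}\label{weights}
A_{pl}=\frac{\sin\theta^\omega_{pr}}{\sin\theta^\omega_{lr}},\qquad
A_{pr}=\frac{\sin\theta^\omega_{lp}}{\sin\theta^\omega_{lr}}.
\end{equation}
All other entries of the $V\times V$ matrix $A=A(\varphi,\omega)$ are zero. Then $v_p=\sum_qA_{pq}v_q$ at every interior vertex. The next statement is a variant of the sinking criteria of \cite{EH}.

\begin{proposition}\label{sink}
If $A$ has spectral radius less than $1$, then $v$ has a southern lift.
\end{proposition}

\begin{proposition}\label{limit}
Let $\varphi_k\to\varphi$ in $Y$, and let $\omega_k$ be strict shortenings of $\varphi_k$ converging to a shortening $\omega$ of $\varphi$. Along a subsequence, the steps of $\varphi_k$ do not depend on $k$, the matrices $A(\varphi_k,\omega_k)$ converge to a matrix $A^\infty$, and the following hold.
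\begin{enumerate}
\item Every simple cycle of steps separates the poles in $\varphi_k$.
\item Say that a step $p\to q$ \emph{survives} if $A^\infty_{pq}>0$. No infinite path of surviving steps starts in the core of $\omega$.
\item If $\omega$ is complete, then $A^\infty$ is nilpotent.
\end{enumerate}
\end{proposition}

A \emph{stress} of $v$ assigns real numbers $\lambda_t$ to the faces of $D$ so that $\sum_t\lambda_td_t(v,z)=0$ for all $z$. Equivalently,
\begin{equation}\label{equilibrium}
\sum_{t=pqr}\lambda_t[qr]=0\quad\text{for each }p\in V,
\end{equation}
the sum being over the oriented faces at $p$. As in Maxwell's treatment of stressed frameworks, we integrate this condition. A \emph{potential} of $\lambda$ assigns a real linear functional $\ell_e$ on $\mathbb C$ to each undirected edge $e$ of $D$, so that $\ell_e=0$ on $\partial D$ and
\begin{equation}\label{potential}
\ell_{pq}-\ell_{qr}=\lambda_t\,[rp]\,\det(v_q,\cdot\,)
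\end{equation}
for each oriented face $t=pqr$, written in any of its three cyclic orders. These functionals \emph{agree at the vertices}, meaning that $g_p:=\ell_e(v_p)$ is the same for all edges $e$ at $p$. Evaluating \eqref{potential} at $v_p$ gives
\begin{equation}\label{convex}
g_p-\ell_{qr}(v_p)=\lambda_t\,[pq]\,[pr].
\end{equation}
In particular, if $t$ has middle $m$ and $v_m=\alpha v_l+\beta v_r$, then $\alpha,\beta>0$ and
\begin{equation}\label{middle}
\lambda_t\geq0\quad\Longleftrightarrow\quad g_m\leq\alpha g_l+\beta g_r.
\end{equation}
The function $g$ is constant on vertical edges and vanishes on $\partial D$ and at a polar vertex. So $\lambda\geq0$ implies $g\leq Ag$.

\begin{proposition}\label{stress}
The following hold.
\begin{enumerate}
\item Every stress of $v$ has a unique potential.
\item Suppose functionals $\ell_e$ vanish on $\partial D$ and agree at the vertices of $v$. Suppose that on the edges of polar faces they coincide with the potential of a stress of $u^{\omega'}$, for some strict shortening $\omega'$. Then they form the potential of a stress of $v$.
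\item If a stress $\lambda\geq0$ is not zero, then $g_p>0$ for some $p$.
\end{enumerate}
\end{proposition}

The three propositions are proved in Section~\ref{sec:aux}.

\subsection{Proof of Lemma \ref{key}}
For $0<\epsilon<1$, the vectors $(1-\epsilon)\omega^*(\varphi,s)$ are strict shortenings and satisfy (1). We show that they satisfy (2) and (3) on $K$ when $\epsilon$ is small.

Otherwise there are $\epsilon_k\to0$ and $(\varphi_k,s_k)\to(\varphi,s)$ at which (2) or (3) fails. Put $\omega_k=(1-\epsilon_k)\omega^*(\varphi_k,s_k)$ and $\omega=\omega^*(\varphi,s)$, and apply Proposition~\ref{limit}. Suppressing the index $k$, we write $(u,z)$ for the coordinates of $\varphi_k$ and $v=u^{\omega_k}$.

If $\omega$ were complete, the spectral radii of $A(\varphi_k,\omega_k)$ would tend to zero, and $v$ would have a southern lift by Proposition~\ref{sink}. So $\omega$ is not complete, $s<1$, and $v$ has no lift for large $k$.

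Let $C$ be the core of $\omega$. By Lemma~\ref{core}, the spans of the edges leaving $C$, both in $u$ and in $v$, have one sign and stay away from $0$ and $\pm\pi$. In particular the core of $\omega^*(\varphi_k,s_k)$ is contained in $C$, so $u=v$ outside $C$.

By Gordan's theorem, $v$ has a nonzero stress $\lambda\geq0$. We will turn it into an almost nonnegative stress of $u$, contradicting the existence of the lift $z$. By Proposition~\ref{stress}, we can normalize $\lambda$ so that $\max g=1$. Let $g^+=\max(g,0)$, and assume that $g^+\to h$ as $k\to\infty$. Then $h\neq0$ and $h\leq A^\infty h$. Thus every vertex with $h>0$ starts an infinite path of surviving steps on which $h>0$. By Proposition~\ref{limit}, $h=0$ on $C$, and $h>0$ on an edge cycle $\gamma$ that separates the poles. The set $C$ lies strictly north of $\gamma$, and the polar faces lie on its south side.

\textbf{Step 1: Removing the negative values north of $\gamma$.}
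For large $k$ we have $g>0$ on $\gamma$. On each nonvertical edge north of $\gamma$, replace $\ell_e$ by the functional with values $g^+$ at its ends. On a vertical edge north of $\gamma$, keep $\ell_e$ if $g>0$ there, and replace it by $0$ otherwise. By Proposition~\ref{stress}(2) we get the potential of a new stress of $v$.

This stress is still nonnegative. For a face with a middle, \eqref{middle} is preserved by taking positive parts. For a face with a vertical edge $qr$, the condition is $g_p\geq\ell_{qr}(v_p)$, by \eqref{convex}, and it holds under either choice. We keep the notation $\lambda,\ell,g$. Now $g\geq0$ on all faces meeting $C$, and $g\to0$ on $C$.

\textbf{Step 2: Lengthening the edges that leave $C$.}
Put $\tilde\ell_e=\ell_e$ if $e$ misses $C$, and $\tilde\ell_e=0$ if both ends of $e$ lie in $C$. If $pq$ leaves $C$, define $\tilde\ell_{pq}$ by the values $0$ at $u_p$ and $g_q$ at $u_q$. By Proposition~\ref{stress}(2), applied to the shortening $0$, this is the potential of a stress $\tilde\lambda$ of $u$. It equals $\lambda$ on faces missing $C$, and vanishes on faces with all vertices in $C$.

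Let $t=pqr$ with $q,r\in C$ and $p\notin C$. By \eqref{convex} for $u$, we have $\tilde\lambda_t[pq][pr]=g_p\geq0$. The two brackets have the same sign, so $\tilde\lambda_t\geq0$.

Let $t=pqr$ with $p\in C$ and $q,r\notin C$. By \eqref{convex} for $v$, we have $\ell_{qr}(v_p)\leq g_p=o(1)$. The edge $pq$ is no longer in $v$ than in $u$. Hence $v_p=\alpha u_p+\beta u_q$, with $\beta\geq0$ and $\alpha$ bounded below by a positive constant. Since $\ell_{qr}(u_q)=g_q\geq0$, we get $\ell_{qr}(u_p)\leq o(1)$. By \eqref{convex} for $u$,
\[
\tilde\lambda_t=-\frac{\ell_{qr}(u_p)}{[pq][pr]}\geq-o(1).
\]

\textbf{Step 3: Pairing with the lift.}
We have $\sum_t\tilde\lambda_td_t(u,z)=0$. Since $\varphi_k\to\varphi$, all $d_t(u,z)$ are bounded below by a positive constant. They are bounded above on the faces meeting $C$, which are nonpolar for $\varphi$. So the negative terms of the sum tend to zero, and therefore $\tilde\lambda\to0$. By \eqref{potential}, $\tilde\ell\to0$. But the values of $\tilde\ell$ at the vertices of $\gamma$ tend to $h>0$. This contradiction proves the lemma.\qed

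\section{Proof of the Auxiliary Propositions}\label{sec:aux}

\subsection{Proof of Proposition \ref{sink}}
For each interior vertex $p$ there are weights $w_{pq}>0$ on all its neighbors, and a number $c_p$, with $\sum_qw_{pq}v_q=c_pv_p$. Indeed, a nonpolar vertex has neighbors on both sides of the line $\R v_p$, and the neighbors of a polar vertex positively span the plane. For $\eta>0$ consider the equations
\begin{equation}\label{system}
(1+\eta c_p)\,y_p=\sum_q(A_{pq}+\eta w_{pq})\,y_q\qquad(p\text{ interior}),
\end{equation}
which $v$ satisfies. For small $\eta$, the nonnegative matrix with entries $(A_{pq}+\eta w_{pq})/(1+\eta c_p)$ in the interior rows, and zero in the others, has spectral radius less than $1$. So \eqref{system} has a solution $y\geq0$ with $y=1$ on $\partial D$. A zero of $y$ would spread to all neighbors and reach $\partial D$, so $y>0$.

Each interior point $v_p/y_p$ is now a strict convex combination of its neighbors, and the boundary is inscribed in the unit circle. By Theorem~\ref{tutte} these points embed $D$. All faces are then oriented like the boundary, which says that $z=-y$ satisfies \eqref{lift}.\qed

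\subsection{Proof of Proposition \ref{limit}}
Pass to a subsequence along which the polar simplices, the signs of the spans and the steps of $\varphi_k$ are constant. Let $N$ be the subcomplex of $D$ on or north of the rim of $\varphi$. It contains every vertex except the polar vertex of $\varphi$, if there is one. This rim is an eastward cycle of $\varphi_k$. Hence every step ends in $N$, and every edge $lr$ in \eqref{weights} belongs to $N$. The spans in $N$ stay away from $\pm\pi$, so the entries \eqref{weights} are bounded, and we may assume that they converge.

\textbf{Part (1).} Lift $\varphi_k$ to the universal cover of the sphere minus its poles, a plane with coordinates longitude and latitude. It suffices to show that this plane contains no simple cycle of steps.

Draw each step as a segment due north, followed, if it crosses a face, by a piece of the edge $lr$. A face has at most one middle, and an edge has only one face directly below it. So a simple cycle of steps gives a simple closed curve. This curve attains its least and its greatest longitude along segments directed north. Its interior would lie on the right of the first segment and on the left of the second, which is impossible.

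\textbf{Part (2).} Work in the lift of $N$ to the same plane, and call the lift of $\partial D$ the \emph{top}. Let $\vartheta$ be a function on the lifted vertices whose differences along edges are the limit spans $\theta^\omega$. It is nondecreasing along eastward edges of $\varphi_k$, and a deck transformation changes it by $2\pi$.

For a lifted vertex $p$, let $E(p)$ be the least value of $\vartheta$ at a top vertex reached from $p$ by a path allowed for $\omega$. Let $W(p)$ be the greatest value at a top vertex from which $p$ is reached. If $p$ lies over the core, both exist and $W(p)\leq\vartheta(p)\leq E(p)$. We claim that the interval $[W,E]$ can only shrink along a surviving step.

This is clear for a step along an edge of limit span zero. By \eqref{weights}, any other surviving step belongs to a face with $\vartheta(l)<\vartheta(p)<\vartheta(r)$. The edge from $l$ to $p$ gives $E(l)\leq E(p)$. Extend $lr$ to a bi-infinite path $P$ of eastward edges of $\varphi_k$ in the lift of $N$. Then $P$ is the graph of a function of longitude, $p$ lies strictly below it, and the top lies on or above it. So an allowed path from $p$ to the top meets $P$ at a vertex $w$. As $\vartheta(w)\geq\vartheta(p)>\vartheta(l)$, the vertex $w$ is $r$ or comes after $r$ on $P$. Hence $E(r)\leq E(p)$. The argument for $W$ is symmetric, and the claim follows.

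A lifted path of surviving steps starting over the core therefore has bounded $\vartheta$, so it visits finitely many vertices. By the proof of Part (1) it never repeats a vertex. Thus it is finite.

\textbf{Part (3).} If $\omega$ is complete, every step ends in the core. By Part (2), the surviving steps form no cycle.\qed

\subsection{Proof of Proposition \ref{stress}}
Here $[pq]=\det(v_p,v_q)$.

\textbf{Part (1).} The right sides of \eqref{potential} sum to zero around a face, because
\begin{equation}\label{cramer}
[qr]\,v_p+[rp]\,v_q+[pq]\,v_r=0.
\end{equation}
By \eqref{equilibrium} they also sum to zero around each vertex. Since $D$ is simply connected, \eqref{potential} has a solution, unique up to adding one functional to all $\ell_e$. At a boundary vertex, \eqref{equilibrium} says that the two boundary edges carry the same functional. So we can make $\ell$ vanish on $\partial D$.

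\textbf{Part (2).} On a nonpolar face, the vectors $v_p,v_q,v_r$ are nonzero and span the plane. The difference of the two functionals at $q$ is a multiple of $\det(v_q,\cdot\,)$, and the three differences sum to zero. As \eqref{cramer} is the only linear relation up to scale, \eqref{potential} holds for a unique $\lambda_t$. On polar faces we keep the given $\lambda_t$. Summing \eqref{potential} around a nonpolar vertex gives \eqref{equilibrium} there, and at a polar vertex nothing has changed.

\textbf{Part (3).} Suppose $g\leq0$, and let $R=\{p:g_p<0\}$. This is a set of nonpolar interior vertices. We first show that it is empty.

At each $p\in R$, place a unit charge on each of the directions due north and due south in $\varphi$. Give the charge to the face that the direction enters, or split it equally between two faces if the direction runs along an edge. We check that each face $t$ meeting $R$ receives at least $1$.

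\emph{Case 1: $t$ has a middle.} By \eqref{middle}, the middle is in $R$, and it contributes $1$.

\emph{Case 2: $t=pqr$ is nonpolar and $qr$ is vertical.} If $g_q=g_r<0$, then $q$ and $r$ contribute $1/2$ each. Otherwise $p\in R$ and $\ell_{qr}(v_q)=0$, and \eqref{convex} gives $\ell_{qr}(v_p)\leq g_p<0$. The third vertex $p'$ of the other face at $qr$ lies on the opposite side of the meridian. So $g_{p'}\geq\ell_{qr}(v_{p'})>0$, a contradiction.

\emph{Case 3: $t$ is polar.} If the south pole is interior to $t$, any vertex of $t$ in $R$ contributes $1$. If it is interior to an edge $qr$, then $g_q=-g_r$, so both vanish, and the third vertex contributes $1$. If it is a vertex, the brackets in \eqref{equilibrium} at that vertex have one sign, so $\lambda=0$ on its star. All edges of the star then carry one functional. This functional is nonpositive on a positively spanning set, so it is zero, and $t$ does not meet $R$.

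Thus at most $2|R|$ faces meet $R$. Suppose $R\neq\emptyset$. The graph spanned by the other $n-|R|\geq4$ vertices of $T$ has at most $2(n-|R|)-4$ regions, and at least one of them is not a face of $T$. Since $T$ has $2n-4$ faces, at least $2|R|+1$ faces meet $R$. This contradiction shows that $g=0$.

By \eqref{convex}, $\lambda$ now vanishes on every face with a middle. Let $z$ be the heights of $\varphi$. On polar faces, $d_t(v,z)=d_t(u,z)>0$. On a nonpolar face with vertical edge $qr$, the number $d_t(v,z)=(z_r-z_q)[pq]$ has the sign of $d_t(u,z)$, because $\omega$ is strict. So $\sum_t\lambda_td_t(v,z)=0$ forces $\lambda=0$.\qed

\section{Dimensions Three and Higher}\label{sec:high}

We identify $S^3$ with the sphere of rays in $\R^4$, and $x\in\R^3$ with the vector $(x,1)$ and its ray. For a finite complex $\mathcal T$, let $\mathcal E(\mathcal T)$ be the space of embeddings in $S^3$ that are geodesic on each simplex. It is open in the space of vertex positions, and $\GL_4(\R)$ acts on it.

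The new phenomenon in dimension three is that a triangulated ball can be almost projectively rigid. Goaoc--Padrol~\cite{GP} proved a related statement for point sets with prescribed orientations. Here the orientations must themselves be forced by the triangulation.

\begin{proposition}\label{rigid}
Let $B\subset\R^3$ be a polyhedral $3$-ball, and let $\eta>0$. Every linear triangulation of $\partial B$, with vertex set $W$, extends to a linear triangulation $\mathcal B$ of $B$ with the following property. There is a continuous map $\varphi\mapsto g_\varphi$ from $\mathcal E(\mathcal B)$ to $\GL_4(\R)/\R_{>0}$ such that $g_\varphi\varphi(w)$ is within $\eta$ of $w$ for all $w\in W$. Moreover $g_{h\varphi}=g_\varphi h^{-1}$, and $g_\varphi=1$ when $\varphi$ fixes all vertices.
\end{proposition}

We use such balls as the parts of a linkage, built from incidence constructions in the manner of von Staudt and Mn\"ev~\cite{Mnev}.

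\begin{proposition}\label{linkage}
For every nonempty finite complex $Z$ there are a linear triangulation $\mathcal T$ of a tetrahedron $\Delta$, not subdividing $\partial\Delta$, and continuous maps $\sigma\from Z\to\mathcal E(\mathcal T)$ and $\rho\from\mathcal E(\mathcal T)\to Z$ such that $\rho\circ\sigma$ is homotopic to the identity. Each $\sigma(z)$ triangulates $\Delta$ and fixes its corners, and $\rho$ is $\GL_4(\R)$-invariant.
\end{proposition}

\subsection{Proof of Theorem \ref{high2}}
Identify a $d$-simplex of the given triangulation projectively with an affine simplex with vertices $a_1,a_2,a_3,b_0,\dots,b_{d-3}$. Let $\beta$ be the face spanned by the $b_i$, and let $b$ be its barycenter. Take $\Delta$ to be the tetrahedron $a_1a_2a_3b$.

Each $\sigma(z)$ gives a triangulation of the $d$-simplex by the simplicial wedge construction. Its simplices are the faces of the joins $\beta*\tau$, with $\tau$ in the link of $b$, and of the joins $\beta'*\tau$, with $\beta'$ a proper face of $\beta$ and $\tau$ a simplex of $\mathcal T$ not containing $b$. The boundary is not subdivided. This defines $T$ and a map $Z\to X(M,T,\psi)$.

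Let $\beta_0$ be the face $b_1\cdots b_{d-3}$, which is empty if $d=3$. Its link in the subdivided simplex is $\mathcal T$, with $b_0$ in place of $b$. Given $\varphi\in X(M,T,\psi)$, lift its restriction to this ball to the model in $\R^{d+1}$, and divide by the span of the image of $\beta_0$. We get an element of $\mathcal E(\mathcal T)$, well defined up to $\GL_4(\R)$ and locally continuous in $\varphi$. For the triangulation constructed from $z$, this element is $\sigma(z)$. Composing with $\rho$ finishes the proof.\qed

\subsection{Proof of Proposition \ref{linkage}}

\textbf{Step 1: Equations.}
After a barycentric subdivision, a set of vertices of $Z$ spans a simplex whenever they are pairwise adjacent. Number the vertices $1,\dots,m$. Take variables $x_i$ and $s_i$ with $s_1=x_1$, and a variable $y_{ij}$ for each nonadjacent pair. Consider the equations
\[
x_i+x_j=y_{ij},\qquad(1+x_i)(1+x_j)=1+y_{ij},\qquad s_{i-1}+x_i=s_i.
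\]
Their solutions correspond to the vectors $x$ with $x_ix_j=0$ for all nonadjacent pairs, and $s_m=\sum x_i$.

\textbf{Step 2: Incidences.}
A \emph{slider} is a point $a_0+ta_1$, in homogeneous coordinates, that moves along a line with parameter $t$. The sliders
\[
(1:0:a),\ (1:2:b),\ (2:2:c)
\]
are collinear exactly when $a+b=c$. The sliders
\[
(1:-1-a:0),\ (0:1:-1-b),\ (1:0:-1-c)
\]
are collinear exactly when $(1+a)(1+b)=1+c$. Place in general position in $\R^3$ one such figure for each equation and one \emph{master} slider for each variable.

Choose two \emph{pinned} points on the line of each slider. For each occurrence $b_0+t'b_1$ of a variable with master $a_0+ta_1$, choose a generic $\kappa$ and two generic pinned points on the line through $a_0+\kappa b_0$ and $a_1+\kappa b_1$. These two points and the two sliders are coplanar exactly when $t=t'$.

The equations have become a list of \emph{constraints}, each saying that three points are collinear or four are coplanar. With all parameters zero, the points are distinct and no quadruple in the list contains three collinear points. So for each constraint $E$ and each solution $x$ near $0$, a projective map $g_E(x)$ takes the points of $E$ from their positions at $0$ to their positions at $x$. We can choose it continuous in $x$, with $g_E(0)=1$.

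\textbf{Step 3: Cages and bodies.}
For each $E$ add five generic points, its \emph{anchors}. Regard the master of $s_m$ as pinned. Surround every other slider and every anchor $q$ by a small tetrahedron, its \emph{cage}. Take the cages so small that slider parameters are finite on them, and that the anchors of each $E$ remain in general position anywhere in their closed cages. In the interior of each face of the cage of $q$, choose a triangle, declare its vertices pinned, and cone it to $q$. Add one further tetrahedron, away from everything else, with pinned vertices.

Choose a polyhedral ball $B_0$ having all pinned points as boundary vertices. For each $E$ choose a ball $B_E$ having the points and anchors of $E$ as boundary vertices. Taking thin tapered neighborhoods of trees, we can arrange that these balls meet each other, the cones and the extra tetrahedron only at the listed points. By Theorem~\ref{bing}, all of these are subcomplexes of a triangulation of a large tetrahedron $\Delta$, in which $\partial\Delta$, the cones and the extra tetrahedron are not subdivided.

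Regard $z\in Z$ as a vector of barycentric coordinates. Move each $B_E$ by $g_E(\epsilon z)$, and keep all other vertices in place. For a fixed small $\epsilon>0$, this is a continuous family of triangulations of $\Delta$. The ball $B_0$ has one vertex displaced, to $s_m=\epsilon$, and does not depend on $z$. Retriangulate the interiors of this $B_0$ and of the $B_E$ by Proposition~\ref{rigid}, with $\eta$ still to be chosen. We obtain $\mathcal T$ and $\sigma$.

\textbf{Step 4: The retraction.}
Normalize $\varphi\in\mathcal E(\mathcal T)$ by the transformation $g_\varphi$ attached to $B_0$. We claim that, as $\eta\to0$, the sliders come uniformly close to a solution with $s_m=\epsilon$.

Take any sequence of normalized embeddings with $\eta\to0$ along which all sliders and anchors converge. The pinned points tend to their prescribed positions. The extra tetrahedron shows that the embeddings preserve orientation. The four cones at $q$ then show that the limit of $q$ lies in its closed cage. So the limits of the anchors of $E$ form a projective frame, and the transformations attached to $B_E$ converge to an invertible projective map. Hence the limit points of $E$ are collinear or coplanar, as required. This proves the claim.

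Let $x_i(\varphi)$ be the parameter of the orthogonal projection of the master of $x_i$ to its line, and put $\delta=\epsilon/(2m)$. Choose $\eta$ so that $x(\varphi)$ is always within $\delta/2$ of a solution with $\sum x_i=\epsilon$. Then $\{i:x_i(\varphi)>\delta\}$ is nonempty and spans a simplex. Let $\rho(\varphi)\in Z$ have barycentric coordinates proportional to $\max(x_i(\varphi)-\delta,0)$. Since $x(\sigma(z))=\epsilon z$, the point $\rho(\sigma(z))$ lies in the smallest simplex containing $z$. A linear homotopy joins $\rho\circ\sigma$ to the identity.\qed

\subsection{Proof of Proposition \ref{rigid}}
Let $G$ be the interior of $B$. Choose a dense set $Q=\{q_1,q_2,\dots\}\subset G$ such that four points of $Q\cup W$ are never coplanar when at least two belong to $Q$. Consider the segments with interior in $G$ that join one of $q_1,\dots,q_k$ to another of these points or to a point of $W$. Together with $\partial B$ they form a linear complex. Extend it to a triangulation $\mathcal B_k$ of $B$ by Theorem~\ref{bing}. We show that some $\mathcal B_k$ has the required property.

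Let $\varphi_k\in\mathcal E(\mathcal B_k)$ be arbitrary. Limits and the words ``almost all $k$'' refer to a fixed nonprincipal ultrafilter. For a convex open set $U\subset G$, let $Q_U$ be $Q\cap U$, possibly with one point of $W\cap\overline U$ added. Any two points of $Q_U$ span an edge of $\mathcal B_k$ for large $k$.

\textbf{Claim 1.} \emph{If five points of $Q_U$ satisfy a nontrivial relation $\sum c_ix_i=0$ in $\R^4$, then for almost all $k$ their images span $\R^4$ and satisfy a relation with the same signs.}

Given linear functionals $f_k$ that vanish at no vertex of $\varphi_k$, color $x\in Q_U$ red if $f_k(\varphi_k(x))<0$ for almost all $k$, and blue otherwise. We first show that if each color occurs at least three times in $U$, then a plane weakly separates the colors.

The boundaries of a red and a blue triangle have linking number zero, because their images lie in opposite open hemispheres. So a segment with red ends misses the interior of the closure of the blue points: otherwise we could complete it to a red triangle and link this with a small blue one. The two closures cover $U$. Hence the red closure contains every such segment and is convex. It has nonempty interior, since otherwise the blue points would be dense in $U$. The same holds with the colors exchanged. The two interiors are disjoint, as two nearby red points in both would span a forbidden segment. This gives the plane.

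Suppose the claim fails. Then, by Stiemke's theorem or because the images do not span, for almost all $k$ there is $f_k\neq0$ with $c_if_k(\varphi_k(x_i))\geq0$ for all $i$. For this argument we may perturb $\varphi_k$ so that these inequalities are strict, the vertices are in general position, and $f_k$ vanishes at none of them. No plane weakly separates the $x_i$ with $c_i>0$ from those with $c_i<0$. So one color, say blue, occurs at most twice in $U$.

Blue does occur at some $x\in U$, since a point outside $U$ is not a convex combination of points of $U$. Choose three tetrahedra, with twelve distinct red vertices in $U$, each containing $x$ in its interior. Add to $f_k$ a multiple of a generic functional vanishing at $\varphi_k(x)$. The twelve signs change at distinct values of the multiplier, so we can make exactly two of them change. In the new coloring each color occurs at least three times, and the blue point $x$ lies inside a red tetrahedron. This contradiction proves Claim 1.

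Fix an open ball $U_0\subset G$ and five points of $Q\cap U_0$, the last lying inside the tetrahedron spanned by the others. Represent them by vectors $e_0,\dots,e_3$ and $e=e_0+\dots+e_3$. If $\varphi(e)$ is interior to a geodesic tetrahedron with vertices $\varphi(e_i)$, there is a unique $g_\varphi\in\GL_4(\R)/\R_{>0}$ such that $g_\varphi\varphi$ fixes these five points. It is continuous and equivariant in $\varphi$. By Claim 1, it is defined for almost all $\varphi_k$. Replace $\varphi_k$ by $g_{\varphi_k}\varphi_k$.

\textbf{Claim 2.} \emph{We have $\varphi_k(x)\to x$ for all $x\in Q\cup W$.}

By Claim 1 and Cramer's rule, exchanging one point at a time, the orientation of any given quadruple in $Q\cap U_0$ is preserved for almost all $k$. Call $x\in U_0$ \emph{stationary} if, for each tetrahedron $\tau$ with vertices in $Q\cap U_0$ and with $x$ in its interior, $x$ lies in the cone on the images of these vertices for almost all $k$. The five chosen points are stationary, by Claim 1. Taking $\tau$ small and using multilinearity, we see that orientations of noncoplanar quadruples are still preserved when some of the four points are stationary and are left in place.

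Suppose a line through two stationary points meets a plane through three noncollinear stationary points transversally at $x\in U_0$. We show that $x$ is stationary. We may take $\tau$ so small that it misses one of the coordinate planes of the basis $e_i$. Inside $\tau$ choose two triangles with vertices in $Q$, both pierced by the line and lying on opposite sides of the plane. These conditions are expressed by orientations, so they hold for the images. The cone on the image vertices of $\tau$ therefore contains $x$ or $-x$, and the coordinate plane excludes $-x$.

Now $e_i+e_j$ is the intersection of the line $e_ie_j$ with the plane through $e$ and the other two basis vectors. Also $e+e_1$ is the intersection of the line $ee_1$ with the plane through $e_0+e_1$, $e_1+e_2$ and $e_3$. So the basis $e_0+e_1,e_1,e_2,e_3$ and its sum are stationary. Iterating in any order, as in the Euclidean algorithm, we find that all nonzero nonnegative integer combinations of the $e_i$ are stationary. A point $x\in Q$ inside the tetrahedron $e_0e_1e_2e_3$ thus lies in arbitrarily small tetrahedra with stationary vertices. Each contains $\varphi_k(x)$ for almost all $k$, so $\varphi_k(x)\to x$.

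It remains to propagate this convergence. Suppose it holds on $Q\cap O$, where $O$ is a nonempty open subset of a convex open set $U\subset G$. Let $x\in Q_U$ and $y=\lim\varphi_k(x)$. For $q\in Q\cap O$ distinct from $x$, choose a point $x'\in O$ of the open segment $qx$. Apply Claim 1 to $q$, $x$ and smaller and smaller triangles around $x'$ pierced by this segment. We find that $y$ lies in the cone spanned by $x'$ and $-q$. This cone lies in the span of $x$ and $q$ and does not contain $-x$. Two choices of $q$ give $y=x$. Since $G$ is connected, and each point of $W$ lies in the closure of a convex open subset of $G$, Claim 2 follows.

If no $\mathcal B_k$ had the required property, we could choose each $\varphi_k$ so that $g_{\varphi_k}$ is undefined or $g_{\varphi_k}\varphi_k$ moves a point of $W$ by at least $\eta$. This contradicts Claims 1 and 2.\qed

\end{document}
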